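\documentclass[12pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathbb O}
\newcommand{\B}{\mathcal B}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The sharp Atiyah--Jones range]{The sharp Atiyah--Jones range for orthogonal and exceptional groups}
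\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exact connectivity of the Atiyah--Jones map for instantons on $S^4$ with structure group $\Spin(n)$, $n\geq 8$, $F_4$, $E_6$, $E_7$ or $E_8$. The optimal slopes of stability are $4$, $5$, $6$, $8$ and $12$.
\end{abstract}

\maketitle

Let $K$ be a simply connected compact simple Lie group and $M_k$ the moduli space of based $K$-instantons of charge $k$ on $S^4$. Forgetting the instanton equation gives a map $j_k\colon M_k\to\Omega^3_kK$. For $K=SU(2)$, Atiyah and Jones \cite{AJ} conjectured that $j_k$ is an equivalence in a range of degrees growing with $k$, and asked what this range is. Taubes \cite{Ta} and Gravesen \cite{Gr} treated the limit $k\to\infty$. Boyer, Hurtubise, Mann and Milgram \cite{BHMM} proved the conjecture with the range $\lfloor k/2\rfloor-2$, and Tian \cite{Ti} extended it to the classical groups. For general $K$, a linear range with unspecified constants is recorded in \cite{HM}. In this note we find the optimal range for all orthogonal and exceptional groups of rank at least $4$.

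A map is called $n$-connected if it is bijective on $\pi_d$ for $d<n$ and surjective on $\pi_n$.

\begin{theorem}\label{main}
Let $K$ and $c$ be as in the table.
\[
\begin{array}{c|ccccc}
K&\Spin(n),\ n\geq 8&F_4&E_6&E_7&E_8\\ \hline
c&4&5&6&8&12
\end{array}
\]
For all $k\geq 1$, the group $H_d(M_k,M_{k-1};\Z)$ is zero for $d<ck$ and non-zero for $d=ck$. For all $k\geq0$, the map $j_k$ is $(c(k+1)-1)$-connected and is not $c(k+1)$-connected.
\end{theorem}

For example, $E_8$-instantons satisfy $\pi_d(M_k)\cong\pi_{d+3}(E_8)$ for $1\leq d\leq 12k+10$. We know of no earlier explicit range for an exceptional group. For $\Spin(n)$ the theorem shows that $n=8$ already has the range of the limit $n\to\infty$, where $M_k\simeq BSp(k)$ by \cite{NS}.

The strategy comes from \O rsnes Jansen and Miller \cite{OJM}. They prove stability for an $\mathbb E_2$-algebra by building it, as a module, from a non-free model which is more stable than configuration space. Our model consists of the instantons all of whose jumping lines have the generic splitting type. The obstacle is that counting the codimensions of the remaining strata cannot give a slope above $2$ (see Remark \ref{slopetwo}). We show that their homology largely cancels, using Milnor fibres of functions on jet spaces.

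We first fix notation. Coefficients lie in an arbitrary field $\F$ unless indicated. Let $G$ be the complexification of $K$, with dual Coxeter number $h$, highest root $\theta$ and Weyl vector $\rho$. The invariant form is normalised by $(\theta^\vee,\theta^\vee)=2$. Put $\varepsilon=2$ for $F_4$ and $\varepsilon=0$ otherwise.

We use the holomorphic description of $M_k$ \cite{At,Do,Ba}; see \cite{BFG} for the following facts. It is the smooth variety of dimension $2hk$ parametrising $G$-bundles on $S=\PP^1_x\times\PP^1_y$ with $c_2=k$, trivialised along $D_\infty=\{x=\infty\}\cup\{y=\infty\}$. Let $\B$ be the smooth stack of $G$-bundles on $\PP^1_y$ trivialised at $\infty$. Such a bundle has a \emph{type} $\lambda$, a dominant element of the coroot lattice, and $\mu$ specialises to $\lambda$ exactly when $\mu\leq\lambda$ \cite{Ra}. Type $0$ is an open point without automorphisms. Its complement is an irreducible Cartier divisor $\Theta$, in which type $\theta^\vee$ is open. The remaining types form a closed substack $\Sigma$; they are those with $N(\lambda):=(\lambda,\lambda)\geq 4$.

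A bundle $E\in M_k$ defines a map $\C\to\B$. The preimage of $\Theta$ is a divisor $\pi(E)\in\Sym^k\C$, with monic equation $p_E$. We call its points the \emph{jumps} of $E$ and always count them with multiplicity. A jump is \emph{singular} if it maps to $\Sigma$, and \emph{regular} otherwise. Away from its jumps $E$ is canonically trivial. Consequently a decomposition of $\pi(E)$ into two disjoint divisors is the same as a way of gluing $E$ from two bundles with disjoint jumps, also in families. This is called \emph{factorisation}.

Write $M_k(V)=\pi^{-1}(\Sym^kV)$ for $V\subset\C$, and $F_m=\pi^{-1}(m\cdot 0)$. Affine changes of $x$ act on $M_k$. Hence $M_1=\C\times F_1$, and $M_k(V)\simeq M_k$ if $V$ is open and convex. Given an open ball $B\subset F_1$, gluing defines the stabilisation map, an open embedding
\[
M_{k-1}(\im x>0)\times\big(\{\im x<0\}\times B\big)\longrightarrow M_k .
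\]
By $(M_k,M_{k-1})$ we mean $M_k$ relative to its image. We quote two results.
\begin{itemize}
\item[(I)] The maps $j_k$ commute with stabilisation up to homotopy and induce an isomorphism $\operatorname{colim}_kH_*(M_k;\Z)\cong H_*(\Omega^3_0K;\Z)$ \cite{Gr}.
\item[(II)] For the groups in Theorem \ref{main}, the minimal nilpotent orbit $\OO\subset\mathfrak g$ is simply connected \cite[\S6.1]{CM}. Moreover $\widetilde H_d(\OO;\Z)=0$ for $d<c$, and $H_c(\OO;\Z)$ is $\Z/2$ for $F_4$ and is free and non-zero otherwise \cite{Ju}.
\end{itemize}

Our first lemma says that jets see all of the local geometry of $M_k$. Let $J_n$ be the smooth stack of maps $\Spec\C[t]/(t^{n+1})\to\B$. For $m\leq n$, let $\Gamma_m\subset J_n$ consist of the jets meeting $\Theta$ to order exactly $m$.

\begin{lemma}\label{jets}
Taking the jet at $x=0$ is a smooth map $r\colon M_k\to J_n$. If $k=m$ and $n$ is large, then $F_m=r^{-1}(\Gamma_m)\to\Gamma_m$ is surjective and its fibres are affine spaces.
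\end{lemma}

\begin{proof}
Let $L$ be the line $x=0$. On first order deformations, $r$ induces
\[
H^1(S,\ad E(-D_\infty))\to H^1((n+1)L,\ad E(-D_\infty)).
\]
The cokernel injects into $H^2(S,\ad E\otimes\mathcal O(-n-2,-1))$, which is Serre dual to $H^0(S,\ad E\otimes\mathcal O(n,-1))$. This is zero because $E$ is trivial on a general line $x=\mathrm{const}$. So $r$ is smooth.

By Beauville--Laszlo gluing, $F_m$ parametrises the arcs $\Spec\C[[t]]\to\B$ meeting $\Theta$ to order $m$. Every jet extends to an arc, which gives surjectivity. The pairs in $F_m\times F_m$ with isomorphic $n$-jets form a decreasing sequence of constructible sets. A pair in all of them has isomorphic arcs, since the sets of isomorphisms of jets are torsors under algebraic groups and so satisfy the Mittag-Leffler condition. The intersection is thus the diagonal. As $\C$ is uncountable, the sequence reaches the diagonal after finitely many steps. From then on, the fibre over a jet is a torsor under its automorphism group. That group is unipotent, because an automorphism of a bundle on $\PP^1$ which is trivial at $\infty$ is unipotent.
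\end{proof}

In particular, $r$ induces an isomorphism on cohomology with supports in $\Gamma_m$, or in the part of $\Gamma_m$ centred in $\Sigma$. This follows from smooth base change and \cite[Proposition 3.3.9]{KS}.

Next we measure the singularities of $\Theta$. Put $\ell=9/2$ for $\Spin(8)$ and $\ell=c+1$ otherwise.

\begin{lemma}\label{slices}
Let $V$ be a variety with a smooth map to $\B$, on which $\Theta$ has the equation $f$.
\begin{enumerate}
\item The jets $\Spec\C[t]/(t^m)\to V$ along which $f$ and all its first derivatives vanish have codimension at least $\ell m$. If only types with $N\leq4$ occur in $V$, they have codimension at least $(c+2)m$.
\item A singular jump has multiplicity at least $2$.
\item The types with $N\geq6$ form a closed substack of codimension at least $7$ for $\Spin(8)$, and at least $10$ for $F_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a type $\lambda$, let $E_\lambda$ be the corresponding bundle, and put $w_\alpha=\br{\alpha,\lambda}$ for roots $\alpha>0$. Consider
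\[
V_\lambda=H^1(\PP^1,\ad E_\lambda)=\bigoplus_{\alpha>0}H^1(\PP^1,\mathcal O(-w_\alpha)).
\]
Multiplying the transition function $y^\lambda$ by exponentials of \v Cech representatives gives a family of bundles over $V_\lambda$. It is equivariant for $\C^*$ acting through $\lambda$. We normalise the action so that each $w_\alpha\geq2$ occurs as a weight $w_\alpha-1$ times. The family is versal at $0$, and hence everywhere by equivariance. The locus of type $\lambda$ has codimension $\dim V_\lambda$, so it is the origin, and all other points have smaller $N$. Since $\sum_{\alpha>0} w_\alpha^2=hN$, the sum of the weights is
\[
\nu=hN-2\br{\rho,\lambda}.
\]

On $V_\lambda$ the equation $f$ is weighted homogeneous, and we claim its weight is $N$. The determinant of $R\Gamma(\PP^1,\ad E(-1))$ has a canonical section, which vanishes on a fixed multiple of $\Theta$. At the origin, $H^0$ and $H^1$ have the weights $-w_\alpha$ and $w_\alpha$ respectively, each $w_\alpha$ times. The section therefore has weight $2hN$. For $\lambda=\theta^\vee$ the space $V_\lambda$ is a line of weight $2=N$ with coordinate $f$, so the multiple is $2h$. This proves the claim. If $N\geq4$, then $w_\alpha\leq\sqrt{2N}<N$, so $f$ has no linear term. This gives (2).

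We now show that
\begin{equation}\label{ineq}
\nu\geq\ell(N-2)\qquad\text{whenever }N\geq4 .
\end{equation}
If $N=4$, all weights are $2$ and $\nu/(N-2)=\dim V_\lambda$ is the number of roots with $w_\alpha=2$. For $\Spin(n)$ this number is $n-2$ for $\lambda=(2,0,\dots)$ and $6$ for $\lambda=(1,1,1,\pm1,0,\dots)$. For $F_4,E_6,E_7,E_8$ there is a single such $\lambda$, and the number is $7,8,10,14$. In every case it is at least $c+2$.

For $\Spin(n)$ and arbitrary $\lambda$, put $x_i=|\lambda_i|\in\Z$. We have $h=n-2$ and $2\rho=(n-2,n-4,\dots)$, so
\[
\nu-\ell(N-2)=2\ell+\sum_i\Big((n-2-\ell)x_i(x_i-1)-(\ell+2-2i)x_i\Big).
\]
The terms with $i\geq4$ are non-negative. The first three are at least $-6,-3,-1$ if $n\geq9$, and at least $-6,-\frac52,-\frac12$ if $n=8$. So \eqref{ineq} holds.

For $F_4,E_6,E_7,E_8$, inequality \eqref{ineq} says that the integer $2\br{\rho,\lambda}$ is at most
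\[
3N+12,\qquad 5N+14,\qquad 9N+18,\qquad 17N+26
\]
respectively. By Cauchy--Schwarz and the formula $(\rho,\rho)=h\dim\mathfrak g/12$, its square is at most $156N$, $312N$, $798N$, $2480N$. This suffices for all even $N\geq6$; for $F_4$ and $N=6$ one uses $\sqrt{936}<31$.

Let $\mathfrak a$ be the ideal generated by $f$ and its first derivatives, and let $0<u<\ell$. We show by induction on $N$ that $|\mathfrak a|^{-2u}$ is locally integrable near points of type $\lambda$. The statement is local for the smooth topology, so we may work on $V_\lambda$. For $N\leq2$ the ideal is trivial. For $N\geq4$ it is generated by the derivatives of $f$, which have weights at most $N-2$. By induction $|df|^{-2u}$ is integrable on a compact shell around $0$ whose translates under $2^{-i}\in\C^*$, $i\geq 0$, cover a punctured neighbourhood of $0$. The integral over the $i$-th translate is at most $4^{-i(\nu-u(N-2))}$ times that over the shell. By \eqref{ineq} the sum converges.

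Thus $\mathfrak a$ has log canonical threshold at least $\ell$. The same argument gives $c+2$ where $N\leq4$. Now (1) follows from Musta\c t\u a's theorem \cite{Mu} that the threshold is the minimum over $m$ of $1/m$ times the codimension in question.

For (3), the codimension of type $\lambda$ is
\[
\dim V_\lambda=2\br{\rho,\lambda}-\#\{\alpha>0:w_\alpha\neq0\}.
\]
For both groups the coroot lattice consists of the vectors in $\Z^4$ with even sum. For $\Spin(8)$ there are $12$ positive roots and $2\rho=(6,4,2,0)$. The type $(2,1,1,0)$ has codimension $7$, and all other types with $N\geq6$ have $2\br{\rho,\lambda}\geq20$. For $F_4$ there are $24$ positive roots and $2\rho=(11,5,3,1)$. The types $(2,1,1,0)$ and $(2,2,0,0)$ have codimensions $10$ and $17$, and all others with $N\geq6$ have $2\br{\rho,\lambda}\geq38$.
\end{proof}

We can now introduce the model from which $M_k$ will be built.

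\begin{definition}
Let $Y_k\subset M_k$ be the open set of bundles all of whose jumps are regular. The multiplicities of the jumps are unrestricted.
\end{definition}

By Lemma \ref{slices}(2) we have $Y_1=M_1$, so stabilisation defines pairs $(Y_k,Y_{k-1})$. We put $Y_{-1}=\varnothing$.

\begin{lemma}\label{labels}
The map $\pi\colon Y_k\to\Sym^k\C$ is a surjective submersion. Each jump $z$ of $E\in Y_k$ has a label $e(E,z)\in\OO$ depending continuously on $(E,z)$, and gluing multiplies labels by non-zero scalars. The labels give a homotopy equivalence from the fibre over $\xi$ to $\OO^{\supp\xi}$. For $k=1$ they give an algebraic fibre bundle $F_1\to\OO$.
\end{lemma}

\begin{proof}
Let $E_z$ be the restriction of $E$ to $x=z$. The conormal line of $\Theta$ at $E_z$ is $H^1(\ad E_z)^\vee=H^0(\ad E_z\otimes\omega_{\PP^1})$. Evaluation at $y=\infty$ identifies it with a line in $\mathfrak g$ spanned by an element of $\OO$. The polynomial $p_E$ generates the pullback of $\mathcal O(-\Theta)$, so it picks out a non-zero vector $e(E,z)$ on this line. Gluing multiplies $p_E$ by a polynomial that does not vanish at $z$.

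By factorisation, it remains to treat $\xi=m\cdot0$. The scheme-theoretic fibre is the preimage under $r$ of the stack of $(m-1)$-jets of $\Theta$. As $\Theta\setminus\Sigma$ is smooth, Lemma \ref{jets} shows that $F_m\cap Y_m$ is non-empty and smooth of codimension $m$. So $\pi$ is a surjective submersion.

The group $G(\C[[t]])$ acts on the variety $F_m$ by changing the trivialisation at $y=\infty$. The action factors through a finite-dimensional quotient, and $e$ is equivariant. It is transitive on $F_m\cap Y_m$. Indeed, by versality the underlying bundle is pulled back from the line $V_{\theta^\vee}$ along an arc $t^mu(t)^2$ with $u$ a unit, and $\theta^\vee(u)$ identifies it with the pullback along $t^m$. Hence $e$ is a map of homogeneous spaces, and so a fibre bundle.

Choose a base point induced from the root subgroup $SL_2$ of $\theta$, with label $e_0\in\mathfrak{sl}_2$. It is fixed by the centraliser $Z$ of this $SL_2$. The stabiliser of $e_0$ in $G$ is the semidirect product of $Z$ and a unipotent group \cite[\S3.7]{CM}. So the fibre over $e_0$ is an orbit of a unipotent group, hence an affine space.
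\end{proof}

\begin{proposition}\label{model}
$H_d(Y_k,Y_{k-1})=0$ for $d<ck$, and $H_{ck}(Y_k,Y_{k-1};\F_2)\neq0$.
\end{proposition}

\begin{proof}
Let $\mathcal H_q$ be the cohomology sheaf of $R\pi_!\F$ on $\Sym^k\C$ whose stalks are, by Poincar\'e duality, the $q$-th homology groups of the fibres of $Y_k$. With $\widetilde H=H_{>0}(\OO)$, the stalk at $\xi$ is the degree $q$ part of
\[
H_*(\OO^{\supp\xi})=\bigoplus_{T\subset\supp\xi}\widetilde H^{\otimes T}.
\]
Germs extend to local sections by displacing compact cycles into nearby fibres. Since labels are continuous, the value of such a section at a nearby $\xi'$ is given by the diagonal map $\OO^{\supp\xi}\to\OO^{\supp\xi'}$. When a point splits into several, the diagonal sends $a\in\widetilde H$ to the sum of the copies of $a$ at these points, plus terms with at least two factors in $\widetilde H$.

The summands with $|T|\geq j$ therefore form a subsheaf. The $j$-th graded piece is the proper pushforward of $\F\boxtimes\mathcal L_{j,q}$ along the addition map
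\[
\Sym^{k-j}\C\times\Conf_j\C\to\Sym^k\C ,
\]
since both sheaves have the same stalks and the same rule for extending germs. Here $\Conf_j$ is the space of unordered configurations, and $\mathcal L_{j,q}$ is the local system whose fibre is the degree $q$ part of $\widetilde H^{\otimes j}$.

On stalks, stabilisation is the inclusion of the summands for which $T$ omits the new point. On the $j$-th graded piece with $j<k$, it is extension by zero from the open subset
\[
\{\im x<0\}\times\Sym^{k-j-1}(\im x>0)\times\Conf_j(\im x>0)
\]
of $\Sym^{k-j}\C\times\Conf_j\C$. This inclusion is a homotopy equivalence of manifolds, so it is an isomorphism on compactly supported cohomology. Only $j=k$ contributes to the cokernel, and the Leray spectral sequence of the pair becomes
\[
E^2_{i,q}=H_i(\Conf_k\C;\mathcal L_{k,q})\ \Longrightarrow\ H_{i+q}(Y_k,Y_{k-1}).
\]
By (II) it vanishes for $q<ck$. Over $\F_2$, the corner $E^2_{0,ck}$ is the $k$-th symmetric power of $H_c(\OO;\F_2)\neq0$.
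\end{proof}

To pass from $Y_k$ to $M_k$ we use some bookkeeping. For a locally closed semialgebraic set $Z\subset M_k$, let $\br Z$ be the complex $R\Gamma_c(Z;\F)$, regraded so that $H_d\br Z=H_c^{4hk-d}(Z)$. This group is $H_d(U,U\setminus Z)$ for any open $U$ in which $Z$ is closed, so it is dual to the cohomology $H^d_Z(M_k)$ with supports. Write $v(C)$ for the lowest degree in which a complex $C$ has homology. We use the following rules.
\begin{itemize}
\item A closed subset $Z'\subset Z$ gives a triangle $\br{Z\setminus Z'}\to\br Z\to\br{Z'}$.
\item A product decomposition coming from factorisation gives a tensor product, and a factor $\R$ coming from translation lowers degrees by $1$.
\item If $Z$ has a continuous semialgebraic map all of whose non-empty fibres are half-open intervals, then $\br Z=0$.
\end{itemize}

The cancellation we need compares a jump of multiplicity $m$ with what remains after a simple jump has split off and been forgotten. Let $\Lambda$ be either $\B$ or $\Sigma$. A superscript $\Lambda$ imposes the condition that the restriction to $x=0$ lies in $\Lambda$.

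\begin{definition}
Let $I=M_1((0,\infty))$, so that $\br I\simeq H_*(\OO)[1]$. Let $\widetilde I\to\br I$ be the part in degrees at least $2$; its cone is $\F[1]$. For $m\geq1$ put
\[
D_m=\{E\in M_m:\pi(E)=(m-1)\cdot0+z\text{ for some real }z\geq0\}.
\]
This is the union of the closed set $F_m$ and the open set $F_{m-1}\times I$. Define
\[
L_m^\Lambda=\operatorname{cone}\big(\br{F_{m-1}^\Lambda}\otimes\widetilde I\to\br{D_m^\Lambda}\big).
\]
We also put $D_0=F_0$ and $L_0^\Lambda=\br{F_0^\Lambda}$.
\end{definition}

Thus $L_0^\B=\F$. As $\br{D_1}=0$, we have $L_1^\B=\widetilde I[1]$, so $v(L_1^\B)\geq c+2$. By Lemma \ref{slices}(2), $L_0^\Sigma=L_1^\Sigma=0$. The next lemma is a topological form of the stationary phase estimate for exponential sums modulo $t^m$ (compare \cite{Ig,ClM}).

\begin{lemma}\label{local}
$v(L_m^\Lambda)\geq cm+2+\varepsilon$ for all $m\geq2$.
\end{lemma}

\begin{proof}
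Take $n$ large. Let $\widehat J_n\to J_n$ be the $\C^*$-torsor of trivialisations of $\mathcal O(\Theta)$ at $t=0$. If a point of $\widehat J_n$ meets $\Theta$ to order at least $i$, the coefficient of $t^i$ in the equation of $\Theta$ is a well-defined complex number. Let $Z_m\subset\widehat J_n$ be the closed subset where the order is at least $m-1$ and the coefficient of $t^{m-1}$ lies in $\R_{\leq0}$. Note that $Z_{m+1}\subset Z_m$.

We first show that
\begin{equation}\label{milnor}
H^d_{Z_m^\Lambda}(\widehat J_n)=0\qquad\text{for }d<\ell m\text{ and }m\geq 2.
\end{equation}
Taking jets preserves smooth covers and fibre products. By descent we may therefore replace $\B$ by a variety $V$ which is smooth over it. It is then enough to show that the derived pushforward of $R\Gamma_{Z_m}\F$ to $V$ vanishes in degrees below $\ell m$. This is local on $V$, so assume that $V$ has \'etale coordinates and that $\Theta$ has the equation $f$.

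A point of $\widehat J_nV$ is now a jet $\gamma$ together with $u\in\C^*$. Write $f(\gamma(t))=\sum a_it^i$, and on $X=\widehat J_nV\times\C^{m-1}$ consider the function
\[
g=ua_{m-1}+u_{m-2}a_{m-2}+\dots+u_0a_0 .
\]
The projection from $\{g\notin\R_{\leq0}\}$ to $\widehat J_nV\setminus Z_m$ is a surjective submersion. Its fibres are $(\C\setminus\R_{\leq0})\times\C^{m-2}$ or $\C^{m-1}$, hence contractible. We may thus replace $Z_m$ by $g^{-1}(\R_{\leq0})\subset X$.

Let $s\in\R_{>0}$ act on $X$ by $t\mapsto st$ and $u_i\mapsto s^{m-1-i}u_i$. This multiplies $g$ by $s^{m-1}$, and contracts the vector bundle $X\to V\times\C^*$ to its zero section. Hence the pushforward of $R\Gamma_{g^{-1}(\R_{\leq0})}\F$ to $V\times\C^*$ is its restriction to the zero section \cite[\S3.7]{KS}. There $g=0$, since $m\geq2$. So the stalk in degree $d$ is $\widetilde H^{d-1}$ of a Milnor fibre of $g$.

By Kato--Matsumoto \cite{KM}, the Milnor fibre is $(\kappa-2)$-connected when the critical locus has codimension $\kappa$. Now $g$ is the coefficient of $t^{m-1}$ in
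\[
(u+u_{m-2}t+\dots+u_0t^{m-1})\,f(\gamma(t)).
\]
Its critical points are thus those where $f$ and all its first derivatives vanish along $\gamma$ modulo $t^m$. Lemma \ref{slices}(1) gives $\kappa\geq\ell m$, and \eqref{milnor} follows. Over the open substack $N\leq4$ we may replace $\ell$ by $c+2$.

Next we show that $L_m^\Lambda$ is dual to the cohomology of $\widehat J_n$ with supports in $Z_m^\Lambda\setminus Z_{m+1}^\Lambda$. Put $U=\C\setminus\R_{\leq0}$. The map $r$ lifts to a smooth map $M_m\times U\to\widehat J_n$ under which the equation of $\Theta$ becomes $u\,p_E(t)$. The preimage of $Z_m\setminus Z_{m+1}$ consists of the pairs $(E,u)$ with $\pi(E)=(m-1)\cdot0+z$ and $uz\in\R_{\geq0}$. The substitution $x\mapsto ux$ identifies it with $D_m\times U$. Pullback therefore gives a map from $\br{D_m^\Lambda}$ to the dual of the cohomology in question.

Split both sides by order of contact, using the leading coefficient to trivialise $\widehat J_n$ over each $\Gamma_i$. The closed part of $Z_m\setminus Z_{m+1}$ is $\Gamma_m\times U$, with preimage $F_m\times U$. On this part our map is an equivalence by Lemma \ref{jets}. The open part is $\Gamma_{m-1}\times\R_{<0}$. Its preimage is $F_{m-1}\times I\times U$, and the jet does not depend on the factor $I$. By Lemma \ref{jets} again, on this part our map is the projection
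\[
\br{F_{m-1}^\Lambda}\otimes\br I\to\br{F_{m-1}^\Lambda}[1].
\]
Its fibre is $\br{F_{m-1}^\Lambda}\otimes\widetilde I$, which proves the duality.

Applying \eqref{milnor} to $m$ and $m+1$ gives $v(L_m^\Lambda)\geq\ell m$. This is the required bound, except for $\Spin(8)$ and $F_4$ with $m=2,3$. In these cases we split the support into its open part over $N\leq4$ and its closed part over $N\geq6$. By Lemma \ref{slices}(3) the latter has real codimension at least $14$, respectively $20$. So $v(L_m^\Lambda)$ is at least $\min(6m,14)\geq4m+2$ for $\Spin(8)$, and at least $\min(7m,20)\geq5m+4$ for $F_4$.
\end{proof}

We spread this estimate first from a point to a ray, and then to a half-plane. Let $R_k=M_k((-\infty,0])$.

\begin{lemma}\label{ray}
$v\br{R_k^\Sigma}\geq ck+2+\varepsilon$ for all $k\geq1$.
\end{lemma}

\begin{proof}
Let $R_k^+$ be the set of bundles whose jumps are real, with at most one positive. It is the union of the closed set $R_k$ and the open set $R_{k-1}\times I$. Let $A_k^\Lambda$ be the cone of $\br{R_{k-1}^\Lambda}\otimes\widetilde I\to\br{R_k^{+,\Lambda}}$. There is a triangle
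\begin{equation}\label{triangle}
\br{R_{k-1}^\Lambda}[1]\to A_k^\Lambda\to\br{R_k^\Lambda}.
\end{equation}
The part of $R_k^+$ with exactly $k-m$ negative jumps is $D_m\times M_{k-m}((-\infty,0))$. Put $T_i=\br{M_i((-\infty,0))}$. The cone can be formed in the derived category of sheaves on $\Sym^k\R$, before taking $R\Gamma_c$. Hence $A_k^\Lambda$ has a finite filtration with quotients
\begin{equation}\label{pieces}
L_m^\Lambda\otimes T_{k-m},\qquad 0\leq m\leq k,
\end{equation}
in which the term $m=0$ is a subobject.

First take $\Lambda=\B$. For $k\geq1$, translating the largest jump to $0$ shows that $\br{R_k}=0$. So $A_k^\B=0$ for $k\geq2$, and \eqref{pieces} gives
\[
v(T_k)\geq\min_{1\leq m\leq k}\big(v(L_m^\B)+v(T_{k-m})\big)-1 .
\]
We have $v(T_0)=0$, $v(T_1)=1$ and $v(L_m^\B)\geq cm+2$ for all $m\geq1$. By induction, $v(T_k)\geq c(k-1)+1$ for all $k\geq1$.

Now take $\Lambda=\Sigma$. Only $m\geq2$ occurs in \eqref{pieces}, so Lemma \ref{local} gives
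\[
v(A_{k+1}^\Sigma)\geq ck+3+\varepsilon .
\]
It remains to see that the connecting map of \eqref{triangle} is zero on homology, since $H_*\br{R_k^\Sigma}[1]$ then injects into $H_*(A^\Sigma_{k+1})$.

For this we let the extra jump move in the plane. The set $R_k^{+,\Sigma}$ is closed in the set of bundles which are singular at $0$ and have at most one jump in $U=\C\setminus\R_{\leq0}$. The complement of $R_k^\Sigma$ in this larger set is $R_{k-1}^\Sigma\times M_1(U)$. By naturality, the connecting map factors through the restriction
\[
H_c^*(R_{k-1}^\Sigma\times F_1\times U)\to H_c^*(R_{k-1}^\Sigma\times F_1\times\R_{>0}).
\]
This is zero, because $H_c^*(U)$ lies in degree $2$ and $H_c^*(\R_{>0})$ in degree $1$.
\end{proof}

Write $M_k(\im x\geq0)=Q_k\sqcup Q_k^\circ$, where $Q_k$ is the closed set of bundles with a singular real jump. For $k\geq1$, vertical translation shows that $\br{M_k(\im x\geq0)}=0$, so $\br{Q_k}\simeq\br{Q_k^\circ}[1]$. The complexes $\br{Q_k^\circ}$ will play the part of the module cells in \cite{OJM}.

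\begin{proposition}\label{cells}
$v\br{Q_k^\circ}\geq ck+\varepsilon$ for all $k\geq1$.
\end{proposition}

\begin{proof}
For $E\in Q_k$, let $x_0$ be the largest singular real jump, and let $n\geq1$ be the number of jumps in $(-\infty,x_0]$. A limit of singular jumps is singular. Hence $n$ is upper semicontinuous, and $x_0$ is continuous where $n$ is constant. Translating $x_0$ to $0$ and factorising identifies the corresponding stratum with
\[
\R\times R_n^\Sigma\times Q'_{k-n},
\]
where $Q'_i\subset Q_i^\circ$ consists of the bundles with no jump in $(-\infty,0]$.

We claim that $\br{Q'_i}\simeq\br{Q_i^\circ}$. Both sets contain the open subset where all jumps have positive real part. On the complement of this subset, translate horizontally so that the least real part of a jump becomes $0$. In both cases the non-empty fibres of this map are half-open intervals, which proves the claim. Therefore
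\[
v\br{Q_k^\circ}=v\br{Q_k}-1\geq\min_{1\leq n\leq k}\big(v\br{R_n^\Sigma}-2+v\br{Q_{k-n}^\circ}\big).
\]
As $\br{Q_0^\circ}=\F$, the result follows by induction from Lemma \ref{ray}.
\end{proof}

All the ingredients are now in place.

\begin{proof}[Proof of Theorem \ref{main}]
For $E\in M_k\setminus Y_k$, let $y_0$ be the least imaginary part of a singular jump, and let $j<k$ be the number of jumps with imaginary part less than $y_0$. On $Y_k$ put $j=k$. The function $j$ is lower semicontinuous, and $y_0$ is continuous where $j<k$ is constant. By factorisation, the stratum with $j<k$ is $W_j\times Q_{k-j}$, where
\[
W_j=\{(y_0,E'):y_0\in\R,\ E'\in Y_j\cap M_j(\im x<y_0)\}.
\]
It meets the image of stabilisation in $W_j'\times Q_{k-j}$. Here $W_j'$ is the open set where $y_0>0$ and $E'$ lies in the image of stabilisation. Forgetting $y_0$ is a homotopy equivalence $(W_j,W_j')\to(Y_j,Y_{j-1})$, and $W_j$ is a manifold of dimension one more than $Y_j$.

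It follows that the complex computing $H_*(M_k,M_{k-1})$ has a finite filtration with quotients
\begin{equation}\label{final}
H_*(Y_j,Y_{j-1})\otimes\br{Q_{k-j}^\circ},\qquad0\leq j\leq k .
\end{equation}
By Propositions \ref{model} and \ref{cells}, all of these vanish in degrees below $ck$. This holds over every field, and the integral groups are finitely generated. So $H_d(M_k,M_{k-1};\Z)=0$ for $d<ck$.

We turn to degree $ck$. For $F_4$ we have $\varepsilon=2$, so the terms $j<k$ of \eqref{final} lie in degrees at least $ck+2$. Hence
\[
H_{ck}(M_k,M_{k-1};\F_2)\cong H_{ck}(Y_k,Y_{k-1};\F_2)\neq0 .
\]

For the other groups $c$ is even and $H^c(\OO;\Q)\neq0$. The orbit $\OO$ is a $\C^*$-bundle over a flag variety, so by the Gysin sequence this group is spanned by pullbacks of Schubert classes. By Lemma \ref{labels}, there is thus a closed subvariety $\Xi\subset F_1$ of codimension $c/2$ with non-zero rational class. Since $F_1$ is connected, we may choose the ball $B$ to be disjoint from $\Xi$.

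Let $Z\subset M_k$ be the closure of the set of bundles glued from $k$ elements of $\C\times\Xi$ with distinct jumps. It has codimension $ck/2$ and misses the open image of stabilisation. So it defines a class in $H^{ck}(M_k,M_{k-1};\Q)$. For disjoint discs $V_1,\dots,V_k$, this class restricts on $M_1(V_1)\times\dots\times M_1(V_k)$ to $[\Xi]\times\dots\times[\Xi]\neq0$. This proves the first statement of the theorem.

In particular $M_k$ is connected and $H_1(M_k;\Z)=0$. The bundles with distinct jumps form a dense Zariski open set, which fibres over $\Conf_k\C$ with simply connected fibre $F_1^k$. So $\pi_1(M_k)$ is a quotient of the braid group. For $k=2$ it is cyclic, hence trivial. In general each standard generator comes from $\pi_1(M_2)$, so $M_k$ is simply connected. So is $\Omega^3_kK$, being an H-space up to homotopy with $H_1=0$ by (I).

Finally, (I) and the first statement show that $H_d(\Omega^3_kK,M_k;\Z)$ is zero for $d<c(k+1)$. In degree $d=c(k+1)$ it is isomorphic to $H_d(M_{k+1},M_k;\Z)\neq0$. The relative Hurewicz theorem completes the proof.
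\end{proof}

\begin{remark}
The case $k=0$ identifies $c$ as the least positive degree in which $\Omega^3K$ has non-zero homotopy. This degree is at most $2$ for the unitary and symplectic groups, which we have not considered. It is $4$ for $\Spin(7)$ and $3$ for $G_2$. For these two groups the estimates of Lemma \ref{slices} are too weak, and we leave their optimal ranges open. For instance, the type $(2,1,1)$ of $\Spin(7)$ has $\nu/(N-2)=4$, while our argument needs this ratio to exceed $c$.
\end{remark}

\begin{remark}\label{slopetwo}
The description of $M_k$ by jumps and their local data goes back to Segal and Gravesen \cite{Se,Gr}. In \cite{BHMM} it is stratified by multiplicities, and the slope $1/2$ is inherited from configuration spaces. The idea of starting instead from a model in which points may collide is taken from \cite{OJM}, where the model is derived from the bounded symmetric powers of \cite{KuM}. Our filtration \eqref{final} is a geometric version of the filtration by module cells used there.

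In \cite{OJM} the module cells are controlled by the relative $\mathbb E_2$-cells, through a general theorem of \cite{GKRW}. That route is not available here. The bundles with a single jump, which is singular, have complex codimension at most $k+c-1$ in $M_k$, so these cells have slope only $2$ for large $k$. The new step is the cancellation in Lemmas \ref{local} and \ref{ray}, which shows that the module cells nevertheless have slope at least $c$.
\end{remark}

\end{document}
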